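\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\date{}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{LemmaA}{Lemma A.1}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\FC{\mathcal FC_b^\infty}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\Sine{\mathrm{Sine}_\beta}

\begin{document}

\begin{center}
{\bf\Large Essential self-adjointness for the infinite Dyson model via Kolmogorov equations: all inverse temperatures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{5mm}

{\bf Abstract}. The Kolmogorov operator of Dyson's Brownian motion with infinitely many particles is considered on smooth cylinder functions. For every $\beta>0$ and $1\le p<\infty$, its closure is shown to generate a semigroup on $L^p(\nu)$ whenever $\nu$ is infinitesimally excessive and satisfies a moment condition. In particular, the operator is essentially self-adjoint in $L^2$ of the $\Sine$ process.

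\vskip .1cm
\noindent{\bf 2020 Mathematics Subject Classification}: 60K35, 47B25, 47D07, 60B20.

\section{Introduction}

Dyson's model with infinitely many particles is the system
\begin{equation}\label{e1.1}
dX_i=\sqrt2\,dB_i+\beta\lim_{r\to\infty}\sum_{j\ne i,\ |X_j|<r}\frac{dt}{X_i-X_j},
\end{equation}
where the $B_i$ are independent Brownian motions and $\beta>0$. It is the bulk limit of the eigenvalue dynamics of \cite{Dy}, and its equilibrium is the $\Sine$ process of \cite{VV}. The equilibrium dynamics was constructed in \cite{Sp} for $\beta=2$, in \cite{Os96}, \cite{Os13} for $\beta=1,2,4$, and in \cite{Su} for all $\beta$. See also \cite{Ts}, \cite{AL} for other constructions and \cite{AS} for ergodicity. A construction by Dirichlet forms selects a self-adjoint extension of the Kolmogorov operator of \eqref{e1.1}. We prove that there is only one such extension.

We begin with the setting and the hypotheses. Let $\Upsilon$ be the space of integer valued Radon measures $\gamma=\sum_i\delta_{x_i}$ on $\R$, with the vague topology. Multiple points are allowed, and sums over $x_i$ or $y$ run over the points of $\gamma$ with multiplicity. We put $\gamma(f)=\sum_if(x_i)$ and write $\gamma^r$ for the restriction of $\gamma$ to $(-r,r)$. The space $\FC$ of cylinder functions consists of all
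\begin{equation}\label{e1.2}
F(\gamma)=g(\gamma(f_1),\dots,\gamma(f_k)),\qquad f_a\in C_c^\infty(\R),\quad g\in C_b^\infty(\R^k).
\end{equation}
A formal use of It\^o's formula in \eqref{e1.1} gives the operator
\begin{align}
L_0F&=\sum_a\partial_ag\;L_0\gamma(f_a)+\sum_{a,b}\partial_a\partial_bg\;\gamma(f_a'f_b'),\label{e1.3}\\
L_0\gamma(f)&=\gamma(f'')+\beta\lim_{r\to\infty}\sum_{i<j,\ |x_i|,|x_j|<r}\frac{f'(x_i)-f'(x_j)}{x_i-x_j},\notag
\end{align}
where the quotient means $f''(x_i)$ if $x_i=x_j$. To control the limit, fix $\theta=1/50$ and set
$$
T_r(\gamma)=\lim_{r'\to\infty}\sum_{r\le|y|<r'}\frac1y,\qquad
V(\gamma)=1+\sup_{k\in\Z}\frac{\gamma([k,k+1])}{(1+|k|)^\theta}+\sup_{r\ge1}|T_r(\gamma)|,
$$
with $V=\infty$ if $T_1$ does not exist. Then $L_0F$ is defined on $\{V<\infty\}$. For $1\le p<\infty$, let $\mathcal M_p$ be the class of probability measures $\nu$ on $\Upsilon$ with the following two properties.

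\begin{itemize}
\item[$(H1)$] {\it $V\in L^{10p}(\Upsilon,\nu)$.}
\item[$(H2)$] {\it There is $c\ge0$ such that $\int L_0F\,d\nu\le c\int F\,d\nu$ for all nonnegative $F\in\FC$.}
\end{itemize}

Following \cite{BBDR}, a measure with $(H2)$ is called {\em infinitesimally excessive}. It is {\em infinitesimally invariant} if $\int L_0F\,d\nu=0$ for all $F\in\FC$. Neither symmetry nor translation invariance nor a Gibbs property is assumed. The problem is to show that the Kolmogorov equation
\begin{equation}\label{e1.4}
\lambda U-L_0U=F
\end{equation}
can be solved with $U\in\FC$ for a set of right hand sides that is dense in $L^p(\Upsilon,\nu)$.

For smooth, decaying pair potentials, essential self-adjointness was obtained in \cite{CPY}. For long range systems such as \eqref{e1.1}, even the uniqueness of Markov extensions was pointed out as an open problem by Katori and Tanemura \cite{KT}. The closest later results known to us concern the quadratic form, for the classical values of $\beta$. Polynomials are a form core \cite{OT}, and the upper and lower Dirichlet forms coincide \cite{KOT}. The latter is deduced from uniqueness for \eqref{e1.1}, and pathwise uniqueness for $\beta\ge1$ is proved in \cite{Ts}. Results of this kind do not exclude further self-adjoint extensions. The lack of a good space of test functions for the generator is noted in \cite{Su} as the obstacle to a $\Gamma_2$-calculus. We know of no earlier proof of essential self-adjointness for any value of $\beta$.

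Our results are the following. First, for all $\beta>0$, $1\le p<\infty$ and $\nu\in\mathcal M_p$, the closure of $(L_0,\FC)$ generates a $C_0$-semigroup on $L^p(\Upsilon,\nu)$ (Theorem \ref{t4.2}). Second, $\Sine$ belongs to every $\mathcal M_p$. Hence $L_0$ is essentially self-adjoint for $\Sine$, both on cylinder functions and on polynomials (Theorem \ref{t5.1}). This settles the question of \cite{KT} in the bulk for every $\beta>0$, including the range $\beta<1$ in which particles collide.

The scheme of the proof is the one used by Barbu, Bogachev, Da Prato and R\"ockner \cite{BBDR} for the porous media equation, following \cite{DR}. One solves \eqref{e1.4} for an approximating dissipative drift, bounds the gradient of the solution by dissipativity, and inserts the solution into the true equation. The error is a gradient times a difference of drifts, whatever the measure $\nu$ may be.

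In \cite{BBDR} the drift is square integrable in the norm of the state space. Here this fails: for $\beta\le1$ even the force between two neighbours is not square integrable under $\Sine$. We therefore replace the Yosida approximation by the finite Dyson system formed by the particles in $(-s,s)$. Two further steps are then needed. We prove a pointwise decay estimate for the gradient, because the difference of drifts is large near $\pm s$. We also average over those $s$ for which $\pm s$ lie in gaps of the configuration, which produces a cylinder function without any bound on second derivatives. That the linearized Dyson dynamics obeys a maximum principle is a basic tool in \cite{EY}, and the cancellation of its singularities against smooth weights is used in \cite{Bo}. We express both through the Dunkl Laplacian, whose maximum principle is due to R\"osler \cite{Ro}.

In \S2 we prove dissipativity and check the hypotheses for $\Sine$. The estimates for finite systems are in \S3, the main theorem is in \S4, and \S5 treats the symmetric case. The appendix identifies certain local functions as cylinder functions. The edge dynamics also studied in \cite{KT} are not treated here.

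\section{Infinitesimal invariance and the reference measures}

For $V(\gamma)<\infty$, $r\ge1$ and $|x|<r$, the force exerted at $x$ by the points outside $(-r,r)$ is $\beta b_r(x)$, where
\begin{equation}\label{e2.1}
b_r(x)=\lim_{r'\to\infty}\sum_{r\le|y|<r'}\frac1{x-y}=-T_r(\gamma)+\sum_{|y|\ge r}\frac{x}{y(x-y)}.
\end{equation}
On smooth symmetric functions on $\R^N$ let
$$
L^{(N)}=\Delta+\beta\sum_{i<j}\frac{\partial_i-\partial_j}{x_i-x_j};
$$
the quotients extend smoothly to the diagonals.

Let $\D$ be the space of functions $G$ on $\Upsilon$ such that $G(\gamma)=G(\gamma^r)$ for some $r\ge1$ and all $\gamma$, and such that $G(x):=G(\sum_{i\le N}\delta_{x_i})$ is smooth on $\R^N$ for every $N$. If $x\in\R^N$ lists the points of $\gamma^r$, we put
\begin{equation}\label{e2.2}
L_0G(\gamma)=L^{(N)}G(x)+\beta\sum_{i=1}^N\partial_iG(x)\,b_r(x_i).
\end{equation}
This does not change when $r$ is increased, and it agrees with \eqref{e1.3}. With $\Gamma(G,G')=\sum_i\partial_iG\,\partial_iG'$ we have the chain rule
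\begin{equation}\label{e2.3}
L_0\Phi(G_1,\dots,G_k)=\sum_a\partial_a\Phi\,L_0G_a+\sum_{a,b}\partial_a\partial_b\Phi\,\Gamma(G_a,G_b).
\end{equation}

\begin{Lemma}\label{l2.1}
Let $R\ge2$, $V(\gamma)<\infty$ and $\sigma=V(\gamma)R^\theta$. The following holds with $C=C(\beta)$.
\begin{enumerate}
\item[{\rm(i)}] $\gamma([k,k+1])\le2\sigma$ for integers $|k|\le6R$, and $\sum_{|y|\ge r}y^{-2}\le C\sigma/r$ for $1\le r\le6R$.
\item[{\rm(ii)}] Let $R\le s\le5R$, $|x|<s$, $|x|\le4R$ and $0<\delta\le1$. If $|x-y|\ge\delta$ for all points $y$ of $\gamma$ with $|y|\ge s$, then $|b_s(x)|\le C\sigma(\delta^{-1}+\log R)$.
\item[{\rm(iii)}] If $f$ is smooth and supported in $[-4R,4R]$, then
$$
|L_0\gamma(f)|\le C(\|f'\|_\infty+\|f''\|_\infty)\,\gamma(\operatorname{supp}f)\,\sigma\log R.
$$
\end{enumerate}
\end{Lemma}
\begin{proof}
Assertion (i) follows from the definition of $V$. For $|x|\le4R$ it gives, together with \eqref{e2.1},
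$$
|b_{5R}(x)|\le C\sigma,\qquad\sum_{|y|<5R}\frac1{1+|x-y|}\le C\sigma\log R.
$$
At most $C\sigma$ points lie within distance $1$ of $x$, so (ii) follows. For (iii) use \eqref{e2.2} with $r=5R$. A pair contributes only if one of its points is in $\operatorname{supp}f$, and its contribution is at most $C(\|f'\|_\infty+\|f''\|_\infty)/(1+|x_i-x_j|)$.
\end{proof}

In particular $|L_0F|\le C_FV^2$ for $F\in\FC$. We write $\|\cdot\|_p$ for the norm of $L^p(\Upsilon,\nu)$. Since a finite measure on $\Upsilon$ is determined by its integrals of the functions $e^{-\gamma(f)}$, $0\le f\in C_c^\infty(\R)$, these functions span a dense subspace of $L^p(\Upsilon,\nu)$. They belong to $\FC$.

The next result is standard, cf.\ \cite[Appendix B]{Eb}.

\begin{Proposition}\label{p2.2}
Let $\nu\in\mathcal M_p$. For $F\in\FC$ and $\lambda>c/p$,
\begin{equation}\label{e2.4}
(\lambda-c/p)\|F\|_p\le\|\lambda F-L_0F\|_p,\qquad(\lambda-c/p)\|F^-\|_p\le\|(\lambda F-L_0F)^-\|_p.
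\end{equation}
Moreover, $L_0$ is well defined on $\nu$-classes and closable in $L^p(\Upsilon,\nu)$. Its closure is denoted by $(L_p,D(L_p))$.
\end{Proposition}
\begin{proof}
If $\Phi\ge0$ is smooth and convex, then \eqref{e2.3} and $(H2)$ give $\int\Phi'(F)L_0F\,d\nu\le c\int\Phi(F)\,d\nu$. Let $\Phi(t)$ tend to $|t|^p$, respectively to $(t^-)^p$, with $\Phi'(0)=0$. H\"older's inequality then gives \eqref{e2.4}.

Put $A=L_0-c/p$ and suppose that $F_k\to0$ and $AF_k\to H$ in $L^p$. For $G\in\FC$ and $\lambda>0$ we have $\|(\lambda-A)(G+\lambda F_k)\|_p\ge\lambda\|G+\lambda F_k\|_p$. Let $k\to\infty$, divide by $\lambda$ and let $\lambda\to\infty$. This gives $\|G-H\|_p\ge\|G\|_p$, hence $H=0$ by density. Constant sequences show that $L_0$ respects $\nu$-classes.
\end{proof}

Let $\mu$ be the law of $\Sine$, with any fixed intensity. We use the following known facts.
\begin{enumerate}
\item[(a)] $\mu$ is translation invariant \cite{VV}, and $\gamma([0,1])$ has finite exponential moments of all orders, by the overcrowding estimate of \cite{HV}.
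\item[(b)] The variance of $\gamma([0,r])$ is at most $C\log(2+r)$, see \cite{NV}.
\item[(c)] (\cite[Theorem 1.1]{DHLM}.) Given the points outside $(-r,r)$ and the number $N$ of points inside, the points inside have a density $\pi$ on $(-r,r)^N$ proportional to
$$
\prod_{i<j}|x_i-x_j|^\beta\;\prod_{i=1}^N\lim_{r'\to\infty}\prod_{r\le|y|\le r'}|1-x_i/y|^\beta.
$$
\end{enumerate}

\begin{Proposition}\label{p2.3}
For every $\beta>0$ one has $V\in L^q(\Upsilon,\mu)$ for all $q<\infty$. If $F\in\FC$, and $G\in\D$ satisfies $\int(G^2+\Gamma(G,G))\,d\mu<\infty$, then
\begin{equation}\label{e2.5}
-\int G\,L_0F\,d\mu=\int\Gamma(F,G)\,d\mu=:\E(F,G).
\end{equation}
In particular $\mu$ is infinitesimally invariant and belongs to every $\mathcal M_p$, with $c=0$.
\end{Proposition}
\begin{proof}
We may assume $q\theta>1$. The $q$-th power of the first supremum in $V$ is at most $\sum_k\gamma([k,k+1])^q(1+|k|)^{-q\theta}$, which is integrable by (a). Put $S(r)=\gamma([1,r))-\gamma((-r,-1])$. Partial summation gives
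$$
\sum_{r\le|y|<r'}\frac1y=\frac{S(r')}{r'}-\frac{S(r)}r+\int_r^{r'}\frac{S(t)}{t^2}\,dt.
$$
By the ergodic theorem $S(r)/r\to0$ a.s., and by the maximal ergodic theorem $\sup_{r\ge1}|S(r)|/r\in L^q$. By (b) and (a), $\|S(t)\|_2\le Ct^{1/2}$ and $\|S(t)\|_{2q}\le Ct$. Interpolation gives $\|S(t)\|_q\le Ct^{1-\alpha}$ for some $\alpha>0$, so $\int_1^\infty|S(t)|t^{-2}dt\in L^q$. Hence $T_r$ exists a.s.\ and $V\in L^q$.

Choose $r$ so that $(-r,r)$ contains the supports of the $f_a$ in \eqref{e1.2}, and condition as in (c). By \eqref{e2.1}, the logarithmic derivative of the one-particle factor in (c) is $\beta b_r$. Thus $\pi L_0F=\sum_i\partial_i(\pi\,\partial_iF)$ off the diagonals. As a function of $x_i$, the product $\pi\,\partial_iF$ is absolutely continuous and compactly supported in $(-r,r)$. Its derivative is integrable over $(-r,r)^N$ because $\beta>0$. Therefore
\begin{equation}\label{e2.6}
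-\int G\,L_0F\,\pi\,dx=\int\sum_{i=1}^N\partial_iF\,\partial_iG\,\pi\,dx
\end{equation}
for all $G\in C^1([-r,r]^N)$. Integration over the exterior gives \eqref{e2.5}.
\end{proof}

\section{Finite particle approximations}

Let $x^{ij}$ be the point obtained from $x\in\R^N$ by exchanging $x_i$ and $x_j$. The Dunkl Laplacian of the symmetric group is
$$
\A v(x)=\Delta v(x)+\beta\sum_{i<j}\Bigl[\frac{(\partial_i-\partial_j)v(x)}{x_i-x_j}-\frac{v(x)-v(x^{ij})}{(x_i-x_j)^2}\Bigr].
$$
By Taylor's formula the bracket extends continuously to $x_i=x_j$, with the value $\frac12(\partial_i-\partial_j)^2v(x)$. On symmetric functions $\A=L^{(N)}$.

The Dunkl operators $D_iv=\partial_iv+\frac\beta2\sum_{j\ne i}(v(x)-v(x^{ij}))/(x_i-x_j)$ commute, and $\A=\sum_iD_i^2$, see \cite{Du}. The Dunkl transform is a bijection of the Schwartz space $\mathcal S(\R^N)$ that turns $D_j$ into multiplication by $\sqrt{-1}\,\xi_j$, see \cite{dJ}. Hence $\lambda-\A$ is a bijection of $\mathcal S(\R^N)$ for $\lambda>0$. It commutes with permutations and with complex conjugation. Since $D_iu=\partial_iu$ for symmetric $u$, we have
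\begin{equation}\label{e3.1}
\partial_iL^{(N)}u=\A\,\partial_iu\qquad\hbox{for smooth symmetric }u.
\end{equation}
The difference terms of $\A$ are here the derivative of the dissipative drift. Their sign gives the following comparison principle, cf.\ \cite{Ro}.

\begin{Lemma}\label{l3.1}
Let $\lambda>0$, $v\in\mathcal S(\R^N)$ and $0\le W\in C^2(\R^N)$. If $(\lambda-\A)v\le(\lambda-\A)W$, then $v\le W$.
\end{Lemma}
\begin{proof}
Otherwise $v-W$ has a positive global maximum. At that point the Laplacian of $v-W$ and all its brackets are nonpositive, so $(\lambda-\A)(v-W)>0$.
\end{proof}

We shall solve \eqref{e1.4} approximately for $F(\gamma)=e^{-\gamma(f)}$, where
\begin{equation}\label{e3.2}
f\in C^\infty(\R),\qquad0<f(x)\le C_f(1+x^2)^{-2},\qquad|f'|\le C_ff.
\end{equation}
Fix a smooth $\kappa\colon\R\to[0,1]$ with $\kappa=1$ on $(-\infty,1]$ and $\kappa=0$ on $[2,\infty)$. For an integer $R\ge16$ put
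$$
h=R^{2\theta}=R^{1/25},\qquad n=20Rh,\qquad\ell=(2n)^{1/2}.
$$
For $x\in\R^N$ let
$$
F_N(x)=\prod_{i=1}^Ne^{-f(x_i)}\kappa(|x_i|/R^7),\qquad u_N=(\lambda-\A)^{-1}F_N,
$$
with $F_0=1$ and $u_0=1/\lambda$. Then $u_N$ is a symmetric Schwartz function and $(\lambda-L^{(N)})u_N=F_N$. From now on, constants $C$ may depend on $\beta$, $\lambda$ and $f$, but not on $R$, $N$ or $\gamma$. Finally, put
$$
w_1(t)=(1+t^2/\ell^2)^{-1},\qquad w_2=w_1^2,\qquad M(x)=\sum_{j=1}^Nw_2(x_j).
$$

\begin{Proposition}\label{p3.2}
There is $\lambda_0=\lambda_0(\beta)\ge1$ such that for $\lambda\ge\lambda_0$ and $N\le2n$ one has $0\le u_N\le1/\lambda$ and
\begin{align}
\sum_{i=1}^N|\partial_iu_N(x)|&\le C,\label{e3.3}\\
|\partial_iu_N(x)|&\le C\Bigl(\frac{\ell^4}{(\ell^2+x_i^2)^2}+\frac{M(x)}{\ell^2+x_i^2}+R^{-7}\Bigr).\label{e3.4}
\end{align}
\end{Proposition}
\begin{proof}
The bounds on $u_N$ follow from Lemma \ref{l3.1} with constant $W$. By \eqref{e3.2},
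$$
|\partial_iF_N|\le Cf(x_i)e^{-\sum_jf(x_j)}+CR^{-7}.
$$
Hence $\sum_i|\partial_iF_N|\le C$ and $|\partial_iF_N|\le C(w_2(x_i)+R^{-7})$. By \eqref{e3.1}, $(\lambda-\A)\partial_iu_N=\partial_iF_N$. Lemma \ref{l3.1}, applied to $v=\sum_i\pm\partial_iu_N$ for each choice of signs and to a constant $W$, gives \eqref{e3.3}.

For \eqref{e3.4} we construct a barrier. In this paragraph and the next, constants depend only on $\beta$. For a function $w$ of one variable,
$$
\A[w(x_i)]=w''(x_i)+\beta\sum_{j\ne i}w[x_i,x_j],\qquad w[t,t']:=\frac{w(t')-w(t)-w'(t)(t'-t)}{(t'-t)^2}.
$$
For $w\in\{w_1,w_2\}$ we claim that
\begin{equation}\label{e3.5}
|w''(t)|+|w[t,t']|\le C\ell^{-2}w_1(t)\bigl(w(t)+w(t')\bigr).
\end{equation}
By scaling we may take $\ell=1$. Then $|w'|\le Cw_1^{1/2}w$ and $|w''|\le Cw_1w$. If $|t'-t|\le\frac12(1+t^2)^{1/2}$, then $w_1\le4w_1(t)$ between $t$ and $t'$, and Taylor's formula gives \eqref{e3.5}. Otherwise $|t'-t|^{-1}\le2w_1(t)^{1/2}$, and we estimate the three terms of the numerator separately.

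Since $N\le\ell^2$ and $w_1\le1$, \eqref{e3.5} yields
$$
\A[w_1(x_i)]\le Cw_1(x_i),\qquad\A[w_2(x_i)]\le C\bigl(w_2(x_i)+\ell^{-2}w_1(x_i)M\bigr).
$$
Summing the second inequality over $i$ gives $\A M\le CM$. As $M$ is symmetric,
$$
\A[w_1(x_i)M]=M\A[w_1(x_i)]+w_1(x_i)\A M+2w_1'(x_i)w_2'(x_i)\le Cw_1(x_i)M,
$$
where we used $|w_1'w_2'|\le Cw_1w_2$ and $w_2(x_i)\le M$. Thus
$$
W=w_2(x_i)+\ell^{-2}w_1(x_i)M+R^{-7}
$$
satisfies $\A W\le C_\beta W$.

Take $\lambda_0=C_\beta+1$. Then $(\lambda-\A)W\ge W$, while $|\partial_iF_N|\le CW$. Lemma \ref{l3.1} gives $\pm\partial_iu_N\le CW$, which is \eqref{e3.4}.
\end{proof}

We also need to know that a very distant particle can be removed.

\begin{Lemma}\label{l3.3}
Let $\lambda\ge\lambda_0$, $N+1\le2n$, $x\in[-2R,2R]^N$ and $|y_0|=3R^3$. Then
$$
|u_{N+1}(x,y_0)-u_N(x)|\le CR^{-2}.
$$
\end{Lemma}
\begin{proof}
Put $d=R^3$ and $Q(x,y)=d^{-2}(|x|^2+(y-y_0)^2)$, and consider the ball $B=\{Q\le1\}\subset\R^{N+1}$. On $B$ we have $|x_i|\le d$, $2d\le|y|\le4d\le R^7$ and $|x_i-y|\ge d$. On smooth functions on $B$ that are symmetric in $x$, let
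$$
\mathcal L=L^{(N)}_x+\partial_y^2+\beta\sum_{i=1}^N\frac{\partial_i-\partial_y}{x_i-y}.
$$
This operator agrees with $L^{(N+1)}$ on $u_{N+1}$, and it is nonpositive at an interior maximum. The function $v=u_{N+1}(x,y)-u_N(x)$ satisfies $|v|\le1$ and
$$
(\lambda-\mathcal L)v=F_N(x)(e^{-f(y)}-1)+\beta\sum_{i=1}^N\frac{\partial_iu_N(x)}{x_i-y}.
$$
By \eqref{e3.2} and \eqref{e3.3}, $|(\lambda-\mathcal L)v|\le C/d$. Also $\mathcal LQ\le Cn^2/d^2\le C/d$. So for large $C'$ the functions $\pm v-Q-C'/d$ have no positive interior maximum, and they are negative on $\partial B$. Hence $|v|\le Q+C'/d$ on $B$. For $x$ as in the statement, $Q(x,y_0)\le8nR^2/d^2=160R^{-3}h\le1$, and the assertion follows.
\end{proof}

\section{Essential maximal dissipativity of $L_0$ on $L^p(\Upsilon,\nu)$}

The central estimate does not involve a measure.

\begin{Proposition}\label{p4.1}
Let $\lambda\ge\lambda_0$ and $F(\gamma)=e^{-\gamma(f)}$ with $f$ as in \eqref{e3.2}. There exist $U_R\in\FC$, $R\ge16$, such that
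\begin{align}
|\lambda U_R-L_0U_R-F|&\le CV^{10}&&\hbox{on }\{V<\infty\},\label{e4.1}\\
|\lambda U_R-L_0U_R-F|&\le C(|T_R|+R^{-1/20})&&\hbox{on }\{V\le R^\theta\}.\label{e4.2}
\end{align}
\end{Proposition}
\begin{proof}
For a configuration with $N$ points, $u$ denotes $u_N$ evaluated at these points.

\medskip\noindent{\it Step 1. Construction.}
Fix $0\le\psi\in C_c^\infty((-2,2))$ with $\psi=3$ on $[-1,1]$. Fix a smooth $\zeta$ with $\zeta(z)\ge\max(z,1/4)$ for all $z$ and $\zeta(z)=z$ for $z\ge1/2$. Let $\delta=1/(200h)$, and for $s\in[R,R+1]$ set
$$
\varphi_s(x)=\psi\Bigl(\frac{|x|-s}\delta\Bigr),\quad a_s=\kappa(\gamma(\varphi_s)),\quad Z=\int_R^{R+1}a_s\,ds,\quad\omega_s=\frac{a_s}{\zeta(Z)}.
$$
Then $\omega_s\ge0$ and $\int\omega_s\,ds\le1$. If $\gamma$ has a point within distance $\delta$ of $\{-s,s\}$, then $\omega_s$ vanishes near $\gamma$. If it has no point within distance $2\delta$, then $a_s=1$. With $\eta(x)=\kappa(|x|/(2R))$ define
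$$
G(\gamma)=\int_R^{R+1}\omega_s(\gamma)\,u(\gamma^s)\,ds,\qquad\Theta(\gamma)=\kappa(\gamma(\eta)/n),\qquad U_R=\Theta G.
$$
The function $u(\gamma^s)$ is smooth as long as no point crosses $\pm s$. So $\omega_s(\gamma)u(\gamma^s)$ is smooth on each $\R^N$, with derivatives bounded uniformly in $s$. Hence $G\in\D$, and $G(\gamma)=G(\gamma^{R+2})$. By Lemma A.1, $U_R\in\FC$.

\medskip\noindent{\it Step 2. The equation for $G$.}
Let $V(\gamma)<\infty$. By \eqref{e2.2}, near a configuration with no point at $\pm s$,
$$
(\lambda-L_0)[u(\gamma^s)]=F(\gamma^s)-E_s,\qquad E_s:=\beta\sum_{|x_i|<s}\partial_iu(\gamma^s)\,b_s(x_i).
$$
The product rule and differentiation under the integral give
\begin{equation}\label{e4.3}
(\lambda-L_0)G=\int_R^{R+1}\Bigl[\omega_sF(\gamma^s)-\omega_sE_s-u(\gamma^s)L_0\omega_s-2\sum_{|x_i|<s}\partial_i\omega_s\,\partial_iu(\gamma^s)\Bigr]ds.
\end{equation}
Only those $s$ contribute for which $\gamma$ has no point within distance $\delta$ of $\{-s,s\}$, and we consider only such $s$.

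Let $\sigma=V(\gamma)R^\theta$, and note that $\log R\le Ch$. Lemma \ref{l2.1}-(ii) gives
\begin{equation}\label{e4.4}
|b_s(x_i)|\le Ch\sigma\qquad\hbox{for }|x_i|<s.
\end{equation}
We have $\|\varphi_s'\|_\infty\le Ch$, $\|\varphi_s''\|_\infty\le Ch^2$ and $\gamma(\operatorname{supp}\varphi_s)\le C\sigma$. Likewise $\|\eta'\|_\infty+\|\eta''\|_\infty\le C/R$ and $\gamma(\operatorname{supp}\eta)\le CR\sigma$. By Lemma \ref{l2.1}-(iii), the functions $H=\gamma(\varphi_s)$ and $H=\gamma(\eta)/n$ satisfy
\begin{equation}\label{e4.5}
\sum_i|\partial_iH|\le Ch\sigma,\qquad|L_0H|\le Ch^3\sigma^2.
\end{equation}
These bounds are preserved by averaging over $s$. By \eqref{e2.3} they are also preserved by composition with functions having bounded first and second derivatives. So they hold for $H=\omega_s$ and $H=\Theta$.

\medskip\noindent{\it Step 3. Proof of \eqref{e4.2}.}
Let $V(\gamma)\le R^\theta$, so that $\sigma\le h$. By Lemma \ref{l2.1}-(i), $\gamma([-4R,4R])\le16Rh<n$, and at most $12h$ points satisfy $R-1\le|x_i|\le R+2$. Hence $Z\ge1-48h\delta>1/2$. It follows that $\Theta=1$ and $\int\omega_s\,ds=1$ near $\gamma$, and in particular $\int L_0\omega_s\,ds=0$. So \eqref{e4.3} becomes
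$$
\lambda U_R-L_0U_R-F=\int_R^{R+1}(I_1-I_2-I_3-2I_4)\,ds,
$$
where
\begin{align*}
I_1&=\omega_s\,(F(\gamma^s)-F(\gamma)),&I_2&=\omega_sE_s,\\
I_3&=(u(\gamma^s)-u(\gamma^R))\,L_0\omega_s,&I_4&=\sum_{|x_i|<s}\partial_i\omega_s\,\partial_iu(\gamma^s).
\end{align*}

Suppose that $x\in\R^N$ consists of some of the points of $\gamma^{R+1}$ and at most one further point. Then $N\le2n$ and $M(x)\le Ch\ell$. Since $\ell^2=40Rh$, \eqref{e3.4} gives
\begin{equation}\label{e4.6}
|\partial_iu_N(x)|\le Ch^2R^{1/2}x_i^{-2}\qquad\hbox{if }R^{3/4}\le|x_i|\le3R^3.
\end{equation}

By \eqref{e3.2} and Lemma \ref{l2.1}-(i), $|I_1|\le C\sum_{|y|\ge R}f(y)\le Ch/R$.

For $I_2$ we split the sum defining $E_s$. We have $|T_s-T_R|\le Ch/R$. If $|x_i|<R^{3/4}$, then \eqref{e2.1} and Lemma \ref{l2.1}-(i) give $|b_s(x_i)|\le|T_R|+ChR^{-1/4}$, and we use \eqref{e3.3}. For the other points we use \eqref{e4.4}, \eqref{e4.6} and $\sum_{|x_i|\ge R^{3/4}}x_i^{-2}\le ChR^{-3/4}$. Altogether,
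$$
|I_2|\le C\bigl(|T_R|+hR^{-1/4}+h^5R^{-1/4}\bigr).
$$

For $I_3$, note that $\gamma^s$ arises from $\gamma^R$ by adding at most $4h$ points $y$ with $R\le|y|<R+1$. Add them one at a time. At each step move $y$ to the point $\pm3R^3$ of the same sign, using \eqref{e4.6}, and apply Lemma \ref{l3.3}. This gives
$$
|u_{N+1}(x,y)-u_N(x)|\le Ch^2R^{1/2}\int_R^\infty t^{-2}dt+CR^{-2}\le Ch^2R^{-1/2}.
$$
Hence $|u(\gamma^s)-u(\gamma^R)|\le Ch^3R^{-1/2}$, and \eqref{e4.5} yields $|I_3|\le Ch^8R^{-1/2}$.

Finally, $\partial_i\omega_s=0$ unless $|x_i|\ge R-1$. So $|I_4|\le Ch^4R^{-3/2}$ by \eqref{e4.5} and \eqref{e4.6}.

As $h=R^{1/25}$, these four estimates give \eqref{e4.2}.

\medskip\noindent{\it Step 4. Proof of \eqref{e4.1}.}
On $\{V\le R^\theta\}$ it follows from \eqref{e4.2}, since $|T_R|\le V$. Let $R^\theta<V(\gamma)<\infty$. If $\gamma(\eta)\ge2n$, then $U_R$ and $L_0U_R$ vanish at $\gamma$. Otherwise each $\gamma^s$ has at most $2n$ points, and Proposition \ref{p3.2} applies. From \eqref{e3.3} and \eqref{e4.3}--\eqref{e4.5} we get
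$$
|G|\le1,\qquad\sum_i|\partial_iG|\le Ch\sigma,\qquad|L_0G|\le Ch^3\sigma^2.
$$
By \eqref{e4.5} for $\Theta$ and the product rule, the left hand side of \eqref{e4.1} is at most $Ch^3\sigma^2=CR^{8\theta}V^2\le CV^{10}$.
\end{proof}

\begin{Theorem}\label{t4.2}
Let $\beta>0$, $1\le p<\infty$ and $\nu\in\mathcal M_p$. Then $(L_0-c/p,\FC)$ is essentially $m$-dissipative on $L^p(\Upsilon,\nu)$. Thus $L_p$ generates a $C_0$-semigroup $(P_t)_{t\ge0}$ with $\|P_t\|\le e^{ct/p}$. It is the only $C_0$-semigroup on $L^p(\Upsilon,\nu)$ whose generator extends $(L_0,\FC)$.
\end{Theorem}
\begin{proof}
Fix $\lambda>\max(\lambda_0,c/p)$, and let $F$ and $U_R$ be as in Proposition \ref{p4.1}. If $V(\gamma)<\infty$, then $V(\gamma)\le R^\theta$ for large $R$, and $T_R(\gamma)\to0$. By \eqref{e4.2}, \eqref{e4.1}, $(H1)$ and dominated convergence,
$$
\lambda U_R-L_0U_R\to F\qquad\hbox{in }L^p(\Upsilon,\nu).
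$$
If $0\le f_0\in C_c^\infty(\R)$ and $\varepsilon>0$, then $f=f_0+\varepsilon\exp(-(1+x^2)^{1/2})$ satisfies \eqref{e3.2}. As $\varepsilon\to0$, $e^{-\gamma(f)}\to e^{-\gamma(f_0)}$ boundedly on $\{V<\infty\}$. So the closure of $(\lambda-L_0)\FC$ contains all the functions $e^{-\gamma(f_0)}$, and hence is the whole space. Proposition \ref{p2.2} and the Lumer--Phillips theorem give the first two assertions.

A generator $A$ extending $L_0$ is closed, so it extends $L_p$. For large $\lambda$, the operator $\lambda-A$ is injective and $\lambda-L_p$ is surjective. Hence $A=L_p$.
\end{proof}

\begin{Corollary}\label{c4.3}
In the situation of Theorem {\rm\ref{t4.2}}, $P_t$ preserves positivity and $P_t1=1$. If $\nu$ is infinitesimally invariant, then it is invariant for $(P_t)_{t\ge0}$.
\end{Corollary}
\begin{proof}
The second inequality in \eqref{e2.4} extends to $D(L_p)$ and shows that the resolvent is positive. Moreover $L_01=0$. In the infinitesimally invariant case $\int L_pF\,d\nu=0$ for all $F\in D(L_p)$, so $\int P_tF\,d\nu$ does not depend on $t$.
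\end{proof}

\section{Essential self-adjointness for the $\Sine$ process}

In this section $\nu=\mu$. Let $\mathcal P$ be the space of functions \eqref{e1.2} with $g$ a polynomial. This is the domain considered in \cite{KT} and \cite{OT}.

\begin{Theorem}\label{t5.1}
Let $\beta>0$. Both $\FC$ and $\mathcal P$ are cores of the generator $L_p$ on $L^p(\Upsilon,\mu)$, for every $1\le p<\infty$. In particular, $(L_0,\FC)$ and $(L_0,\mathcal P)$ are essentially self-adjoint on $L^2(\Upsilon,\mu)$, and they have the same closure.
\end{Theorem}
\begin{proof}
For $\FC$, apply Proposition \ref{p2.3} and Theorem \ref{t4.2}. By \eqref{e2.5} the operator $L_2$ is symmetric. Being also $m$-dissipative, it is self-adjoint.

Now fix $f_1,\dots,f_k$. For any smooth $g$, \eqref{e1.3} and Lemma \ref{l2.1} give
$$
|F|+|L_0F|\le CV^2\max_{|\alpha|\le2}|\partial^\alpha g|(\gamma(f_1),\dots,\gamma(f_k)).
$$
Suppose that $\partial^\alpha g_j\to\partial^\alpha g$ pointwise and $|\partial^\alpha g_j(t)|\le Ce^{C|t|}$ for $|\alpha|\le2$. Then $F_j\to F$ and $L_0F_j\to L_0F$ in $L^p(\Upsilon,\mu)$, because $V$ has all moments and the $\gamma(f_a)$ have all exponential moments.

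In this sense a polynomial is a limit of compactly supported functions. So $\mathcal P\subset D(L_p)$ and $L_p=L_0$ on $\mathcal P$. Conversely, a function in $C_b^\infty(\R^k)$ is a limit of trigonometric polynomials: cut it off, extend it periodically and take Fej\'er means. A trigonometric polynomial is the limit of its Taylor polynomials. Hence $\mathcal P$ is a core.
\end{proof}

Let $\D^\mu$ be the set of functions $G$ admitted in Proposition \ref{p2.3}. The {\em upper} Dirichlet form is the closure of $(\E,\D^\mu)$. The {\em lower} one is the increasing limit, as $r\to\infty$, of the closures of the forms $\E_r(G,G)=\int\sum_{|x_i|<r}(\partial_iG)^2d\mu$ on $\D^\mu$, see \cite{KOT}.

\begin{Corollary}\label{c5.2}
For every $\beta>0$, the closure of $(\E,\FC)$ is the only nonnegative closed symmetric form on $L^2(\Upsilon,\mu)$ whose generator extends $(L_0,\FC)$ or $(L_0,\mathcal P)$. Thus Markov uniqueness holds. In particular, this form is equal to both the upper and the lower Dirichlet form.
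\end{Corollary}
\begin{proof}
By Theorem \ref{t5.1} the generator of any such form is $L_2$, and the Friedrichs extension provides one such form. Let $F\in\FC$. Identity \eqref{e2.5} holds for $G\in\D^\mu$, and also with $\E_r$ in place of $\E$ if $r$ is large. Since $L_0F\in L^2(\Upsilon,\mu)$, it extends to all $G$ in the domain of the upper, respectively the lower, form. So both generators extend $(L_0,\FC)$.
\end{proof}

The theorem also gives an explicit description of the domain of the generator. For $F\in\FC$ put
$$
\Gamma_2(F)=\sum_{i,j}(\partial_i\partial_jF)^2+\beta\sum_{i<j}\Bigl(\frac{\partial_iF-\partial_jF}{x_i-x_j}\Bigr)^2,
$$
where the sums run over all points of $\gamma$.

\begin{Corollary}\label{c5.3}
For $F\in\FC$ one has $\int(L_0F)^2d\mu=\int\Gamma_2(F)\,d\mu$. Hence $D(L_2)$ is the completion of $\FC$ in the norm $\bigl(\int(F^2+\Gamma_2(F))\,d\mu\bigr)^{1/2}$.
\end{Corollary}
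\begin{proof}
Condition on the exterior of $(-r,r)$ as in the proof of Proposition \ref{p2.3}. Then $L_0F$ is smooth on $[-r,r]^N$. Since $b_r'(x)=-\sum_{|y|\ge r}(x-y)^{-2}$, differentiation of \eqref{e2.2} gives
$$
\tfrac12L_0\Gamma(F,F)-\sum_{i=1}^N\partial_iF\,\partial_iL_0F=\Gamma_2(F)
$$
off the diagonals. Integrate this against $\pi$. The first term contributes zero, by \eqref{e2.6} for the pair $\Gamma(F,F)$, $1$. Indeed, the proof of \eqref{e2.6} only uses that the first function is smooth, symmetric and independent of the points near $\pm r$. The second term contributes $\int(L_0F)^2\pi\,dx$, by \eqref{e2.6} with $G=L_0F$. Now integrate over the exterior and use Theorem \ref{t5.1}.
\end{proof}

\vskip .3in
\centerline{{\large Appendix. Local functions as cylinder functions}}
\vskip .2in

We use Schwarz's theorem \cite{Sc}: a smooth function on $\R^m$ that is invariant under a compact group of orthogonal maps is a smooth function of any finite set of generators of the algebra of invariant polynomials. For the symmetric group acting on $(\R^2)^k$, finitely many power sums $\sum_jP(z_j)$, with $P$ a polynomial on $\R^2$, generate this algebra \cite[Chapter II]{We}.

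\begin{LemmaA}
Let $G\in\D$ satisfy $G(\gamma)=G(\gamma^r)$ for all $\gamma$. Let $0\le\eta\in C_c^\infty(\R)$ be equal to $1$ on $J=(-r-1,r+1)$, and let $n>0$. Then $\kappa(\gamma(\eta)/n)G\in\FC$.
\end{LemmaA}
\begin{proof}
Let $k\ge2n$ be an integer and let $e$ be a point of the unit circle $S^1\subset\R^2$. Choose a smooth map $\tau\colon\R\to S^1$ that equals $e$ outside $J$ and maps $J$ diffeomorphically onto $S^1\setminus\{e\}$. On $(S^1)^k$ define
$$
\widehat G(z_1,\dots,z_k)=G\Bigl(\sum_{j:\,z_j\ne e}\delta_{\tau^{-1}(z_j)}\Bigr).
$$
This function is symmetric. It is smooth, since it does not depend on $z_j$ when $z_j$ is near $e$. Extend it to a smooth symmetric function on $(\R^2)^k$. By Schwarz's theorem,
$$
\widehat G=g\Bigl(\sum_jP_1(z_j),\dots,\sum_jP_l(z_j)\Bigr)\qquad\hbox{on }(S^1)^k.
$$
We may assume that $P_a(e)=0$ and, by compactness, that $g\in C_c^\infty(\R^l)$. Then $f_a=P_a\circ\tau\in C_c^\infty(\R)$.

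If $\gamma(J)\le k$, take for the $z_j$ the images of the points of $\gamma$ in $J$, completed by copies of $e$. This gives $G(\gamma)=g(\gamma(f_1),\dots,\gamma(f_l))$. If $\gamma(J)>k$, then $\kappa(\gamma(\eta)/n)=0$. So for all $\gamma$,
$$
\kappa(\gamma(\eta)/n)\,G(\gamma)=\kappa(\gamma(\eta)/n)\,g(\gamma(f_1),\dots,\gamma(f_l)).\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} T. Assiotis and F. Li, {\it Infinite-dimensional Dyson Brownian motion(s)}, arXiv:2609.26386, 2026.

\bibitem{AS} T. Assiotis and K. Suzuki, {\it Sine beta is tail trivial}, arXiv:2610.10849, 2026.

\bibitem{BBDR} V. Barbu, V.I. Bogachev, G. Da Prato and M. R\"ockner, {\it Weak solutions to the stochastic porous media equation via Kolmogorov equations: the degenerate case}, J. Funct. Anal., {\bf 237}, 54--75, 2006.

\bibitem{Bo} P. Bourgade, {\it Extreme gaps between eigenvalues of Wigner matrices}, J. Eur. Math. Soc., {\bf 24}, 2823--2873, 2022.

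\bibitem{CPY} V. Choi, Y.M. Park and H.J. Yoo, {\it Dirichlet forms and Dirichlet operators for infinite particle systems: essential self-adjointness}, J. Math. Phys., {\bf 39}, 6509--6536, 1998.

\bibitem{DR} G. Da Prato and M. R\"ockner, {\it Singular dissipative stochastic equations in Hilbert spaces}, Probab. Theory Relat. Fields, {\bf 124}, 261--303, 2002.

\bibitem{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"{\i}da, {\it DLR equations and rigidity for the Sine-beta process}, Comm. Pure Appl. Math., {\bf 74}, 172--222, 2021.

\bibitem{Du} C.F. Dunkl, {\it Differential-difference operators associated to reflection groups}, Trans. Amer. Math. Soc., {\bf 311}, 167--183, 1989.

\bibitem{Dy} F.J. Dyson, {\it A Brownian-motion model for the eigenvalues of a random matrix}, J. Math. Phys., {\bf 3}, 1191--1198, 1962.

\bibitem{Eb} A. Eberle, {\it Uniqueness and non-uniqueness of semigroups generated by singular diffusion operators}, Lecture Notes in Math., {\bf 1718}, Springer, 1999.

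\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, {\it Gap universality of generalized Wigner and $\beta$-ensembles}, J. Eur. Math. Soc., {\bf 17}, 1927--2036, 2015.

\bibitem{HV} D. Holcomb and B. Valk\'o, {\it Overcrowding asymptotics for the $\Sine$ process}, Ann. Inst. H. Poincar\'e Probab. Statist., {\bf 53}, 1181--1195, 2017.

\bibitem{dJ} M.F.E. de Jeu, {\it The Dunkl transform}, Invent. Math., {\bf 113}, 147--162, 1993.

\bibitem{KT} M. Katori and H. Tanemura, {\it Markov property of determinantal processes with extended sine, Airy, and Bessel kernels}, Markov Process. Related Fields, {\bf 17}, 541--580, 2011.

\bibitem{KOT} Y. Kawamoto, H. Osada and H. Tanemura, {\it Uniqueness of Dirichlet forms related to infinite systems of interacting Brownian motions}, Potential Anal., {\bf 55}, 639--676, 2021.

\bibitem{NV} J. Najnudel and B. Vir\'ag, {\it Uniform point variance bounds in classical beta ensembles}, Random Matrices Theory Appl., {\bf 10}, 2150033, 2021.

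\bibitem{Os96} H. Osada, {\it Dirichlet form approach to infinite-dimensional Wiener processes with singular interactions}, Comm. Math. Phys., {\bf 176}, 117--131, 1996.

\bibitem{Os13} H. Osada, {\it Interacting Brownian motions in infinite dimensions with logarithmic interaction potentials}, Ann. Probab., {\bf 41}, 1--49, 2013.

\bibitem{OT} H. Osada and H. Tanemura, {\it Cores of Dirichlet forms related to random matrix theory}, Proc. Japan Acad. Ser. A, {\bf 90}, 145--150, 2014.

\bibitem{Ro} M. R\"osler, {\it Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys., {\bf 192}, 519--542, 1998.

\bibitem{Sc} G.W. Schwarz, {\it Smooth functions invariant under the action of a compact Lie group}, Topology, {\bf 14}, 63--68, 1975.

\bibitem{Sp} H. Spohn, {\it Interacting Brownian particles: a study of Dyson's model}, in Hydrodynamic Behavior and Interacting Particle Systems, IMA Vol. Math. Appl., {\bf 9}, Springer, 151--179, 1987.

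\bibitem{Su} K. Suzuki, {\it Curvature bound of Dyson Brownian motion}, Comm. Math. Phys., {\bf 406}, 2025; arXiv:2301.00262.

\bibitem{Ts} L.-C. Tsai, {\it Infinite dimensional stochastic differential equations for Dyson's model}, Probab. Theory Relat. Fields, {\bf 166}, 801--850, 2016.

\bibitem{VV} B. Valk\'o and B. Vir\'ag, {\it Continuum limits of random matrices and the Brownian carousel}, Invent. Math., {\bf 177}, 463--508, 2009.

\bibitem{We} H. Weyl, {\it The classical groups}, Princeton University Press, 1946.

\end{thebibliography}
\end{document}
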